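# The sharp smoothness threshold for moments of the number of zeros and critical points of Gaussian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** How smooth must a Gaussian field $F:\mathbb R^d\to\mathbb R^d$ be for its number of zeros in a cube to have a finite $p$-th moment? For stationary fields with non-degenerate spectrum, including gradient fields, we show that the critical Hölder exponent is, in every dimension,
$$s_*(p)=\max_{k\in\mathbb N,\ k\ge1}\frac{kp}{p-1+k(k+1)/2}\sim\sqrt{p/2}.$$
For Gaussian fields of which only the value $F(x)$ is assumed non-degenerate, the critical exponent is $p$. For smooth non-Gaussian fields whose derivatives have all moments, a bounded one-point density makes every moment of the zero count finite.

## 1. Introduction

Let $F$ be a random map from an open set $U\subset\mathbb R^d$ to $\mathbb R^d$, and let $N(F,B)$ be its number of zeros in a compact set $B\subset U$. If $F=\nabla f$, this counts the critical points of $f$. Rice's formula expresses the factorial moments of $N$ as integrals that are singular on the diagonals. Deciding when they are finite is a problem going back to Cramér–Leadbetter and Belyaev in the 1960s.

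### Previous results

* For stationary Gaussian processes on the line, finiteness of the first moment was characterized by Itô and Ylvisaker, and of the second by Geman and Kratz–León; see [K]. Second moments for fields are treated in [AzL].
* For higher moments on the line, Belyaev and Cuzick [C] showed that finiteness is equivalent to the convergence of a singular multiple integral comparable to the Rice integral. Cuzick verified convergence for special covariances. Further criteria are in [M, MV].
* Improving on Nualart and Wschebor, Armentano, Azaïs, Dalmao, León and Mordecki [A+] obtained the moments $p\le k(k+1)/2-2$ for stationary Gaussian processes on the line with $C^k$ paths, when the spectral support has an accumulation point. They describe the problem as open beyond the second moment, and the optimality of their bound as unknown.
* In dimension $d\ge2$, after the third-moment bound of [BMM], Gass–Stecconi [GS] and Ancona–Letendre [AL] proved that the $p$-th moment is finite if $F$ is Gaussian and $C^p$ with non-degenerate $(p-1)$-jets. For critical points, [GS] requires $f\in C^{p+1}$ with non-degenerate $p$-jets.

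To my knowledge, the last two items are the best general smoothness criteria available.

### New results

Write $s=r+\alpha$ with $r$ an integer and $0<\alpha\le1$, and let $C^s$ mean locally $C^{r,\alpha}$. For real $p\ge1$ put
$$b_k=\frac{k(k+1)}2-1,\qquad s_*(p)=\max_{k\ge1}\frac{kp}{p+b_k}.$$
This function is continuous and equals $1$ on $[1,2]$. Some values are $s_*(3)=6/5$, $s_*(4)=4/3$, $s_*(9)=2$, $s_*(20)=3$ and $s_*(35)=4$.

Call a Gaussian field **rich** if every jet of every finite order, at every point, is the jet of a $C^\infty$ element of its Cameron–Martin space. This requires no smoothness of the paths.

A real stationary field is rich whenever its spectral measure $\mu$ is not supported in an algebraic hypersurface. Indeed, its Cameron–Martin space contains the smooth functions $\int e^{i\lambda\cdot x}\psi(\lambda)\,d\mu$ with $\psi$ bounded, Hermitian and compactly supported. If a real polynomial $A$ is such that $A(\partial)$ annihilates all of them at one point, then $A(i\lambda)=0$ on $\operatorname{supp}\mu$, so $A=0$. A vector field with independent rich components is rich.

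**Theorem 1.** Let $d\ge1$.

(a) Let $F$ be a rich Gaussian field $U\to\mathbb R^d$, or the gradient of a rich real Gaussian field. If $p\ge1$ and $F$ has $C^s$ paths with $s>s_*(p)$, then $\mathbb E N(F,B)^p<\infty$ for every compact $B\subset U$.

(b) If $1<s<s_*(p)$, there is a stationary Gaussian field $F$ with $C^s$ paths such that $\mathbb E N(F,B)^p=\infty$ for every cube $B$. It can be chosen to have independent components, or to be a gradient. In both cases the underlying real fields have everywhere positive spectral densities, and so are rich.

For stationary fields and integer moments, the comparison is as follows.

| Paths of $F$ | $C^2$ | $C^3$ | $C^4$ |
|---|---|---|---|
| Highest moment from [A+, GS, AL], $d=1$ | 2 | 4 | 8 |
| Highest moment from [GS, AL], $d\ge2$ | 2 | 3 | 4 |
| Finite by Theorem 1(a), every $d$ | 8 | 19 | 34 |
| Can be infinite by Theorem 1(b) | 10 | 21 | 36 |

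**Corollary.** Let $p>2$. Every stationary Gaussian process on $\mathbb R$ with positive variance and $\int|\lambda|^\beta d\mu<\infty$ has a finite $p$-th moment of level crossings on bounded intervals if $\beta>2s_*(p)$. This is false if $\beta<2s_*(p)$. In particular, the critical spectral exponent is $12/5$ for the third moment and $8/3$ for the fourth.

The next two results assume no non-degeneracy of derivatives.

**Theorem 2.** Let $s>1$, and let $F:U\to\mathbb R^d$ be a Gaussian field with $C^s$ paths such that each $F(x)$ is non-degenerate. Then $\mathbb E N(F,B)^p<\infty$ for $1\le p<s$. For every $p>s$ and every $d$, the conclusion fails for some such field.

In particular, the number of critical points of Berry's random wave has all moments. Its jets are degenerate, and [GS] leaves this model open.

**Theorem 3.** Let $s>1$, and let $F:U\to\mathbb R^d$ be any random field whose $C^s$ norm on each compact cube has all moments. Suppose that $F(x)$ has a density that is bounded, locally uniformly in $x$. Then $\mathbb E N(F,B)^p<\infty$ for $1\le p<1+(s-1)/d$.

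Sharpness in Theorems 1 and 2 concerns smoothness classes; an individual field may have more moments. I do not decide the endpoints $s=s_*(p)$ and $s=p$, and I do not claim that Theorem 3 is sharp.

### Method

Azaïs, León and Wschebor [ALW] write moments of level functionals as multi-point Rice integrals, resolve the diagonal singularity by regression, and relate level curves to counts on slices. We use a similar multi-point integral for the time spent within distance $a$ of a level, keeping $a$ positive. The resulting integral contains no derivatives, and its diagonal singularity produces $s_*(p)$.

To pass to zeros, we show that many zeros force many short curves on which $F$ is very small. This uses Yomdin's method of local polynomial approximation [YC], in the spirit of the coarse zero counts of [B+]. Slicing these curves gives an induction on the dimension with no loss in the exponent.

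### Conventions

We use the maximum norm on $\mathbb R^d$, and $|S|$ denotes Lebesgue measure. Put $Q=[0,1]^d$. Always $s>1$, and $\|F\|$ is the $C^s(Q)$ norm, normalized to dominate the supremum and the Lipschitz constant. The scales $\delta,\delta',\eta,\rho$ lie in $\{1,\frac12,\frac14,\dots\}$. A $\delta$-cube is a closed dyadic subcube of $Q$ of side $\delta$. Constants $C,c$ may depend on fixed parameters, including $\varepsilon$, but never on $\delta$.

We use three standard facts about semialgebraic families [vdD]. Polynomial coefficients count as parameters of the family, so the bounds do not depend on them.

* Projections of semialgebraic sets are semialgebraic, and the members of a family have a uniformly bounded number of connected components.
* A point can be chosen semialgebraically in each nonempty member of a family.
* A semialgebraic map on a subset of $\mathbb R^2$ is $C^2$ on an open set whose complement in the domain has area zero.

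## 2. A Rice integral at positive resolution

Let $\mathcal P_D$ be the set of polynomials $\pi(t)$ of degree at most $D$ with coefficients in $[-1,1]$, with the uniform probability. Averages over such polynomials are written $\langle\cdot\rangle$. Call $(D,p,s)$ **admissible** if either

1. $D=0$ and $1\le p\le s$, or
2. $D=\lceil p\rceil$, $p\ge1$ and $s>s_*(p)$.

**Lemma 1.** Let $(D,p,s)$ be admissible. Let $S\subset[0,1]$ and $g:S\to\mathbb R$ be measurable, and let $a>0$. Then $\Lambda=|\{t\in S:|\pi(t)-g(t)|\le a\}|$ satisfies
$$\langle\Lambda^p\rangle\le C(p,s)\,|S|\,a^{p/s}.$$

*Proof.* Since $\Lambda\le|S|\le1$, we may assume $a\le1/2$. Averaging over the constant coefficient gives $\langle\Lambda^p\rangle\le\langle\Lambda\rangle\le a|S|$. This settles case 1.

For case 2, put $e(p)=\min_k(p+b_k)/k=p/s_*(p)$. We claim that for integers $1\le n\le D$,
$$\langle\Lambda^n\rangle\le C|S|\,a^{e(n)}\log^{n+1}(1/a).\tag{1}$$
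The lines with indices $k$ and $k+1$ in the definition of $e$ cross at the integer $1+k(k+1)/2$. So $e$ is affine between consecutive integers. Hölder's inequality and $e(p)>p/s$ then show that (1) implies the lemma.

The case $n=1$ is done. For $n\ge2$,
$$\langle\Lambda^n\rangle=\int_{S^n}\operatorname{Prob}\big(|\pi(t_j)-g(t_j)|\le a\text{ for all }j\big)\,dt.\tag{2}$$
At the cost of a factor $n!$, restrict to tuples in which each $t_j$, $j\ge2$, is a point of $\{t_j,\dots,t_n\}$ farthest from $\{t_1,\dots,t_{j-1}\}$. Call this distance $r_j$. Then $r_2\ge\dots\ge r_n$. Put
$$\ell=(r_2\cdots r_n)^{1/(n-1)},\qquad \omega_j(t)=\prod_{i<j}(t-t_i).$$

Let $d_1\le\dots\le d_{j-1}$ be the distances from $t_j$ to its predecessors. The point $t_j$ and its $m$ nearest predecessors are within $2d_m$ of each other. All but the earliest of these points therefore have $r_i\le2d_m$, so $r_{j-m+1}\le2d_m$. Multiplying over $m$ gives
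$$|\omega_j(t_j)|\ge2^{1-j}r_2\cdots r_j\ge2^{1-j}\ell^{j-1}.$$

Expand $\pi=\sum_{j=1}^{D+1}\beta_j\omega_j$, taking $t_i=0$ for $i>n$. This is the divided-difference device of [C]. The vector $\beta$ has uniformly bounded density and support. Also, $\pi(t_j)$ equals $\beta_j\omega_j(t_j)$ plus a function of $\beta_1,\dots,\beta_{j-1}$. Integrating the $\beta_j$ in decreasing order bounds the integrand of (2) by
$$C\prod_{j=0}^{n-1}\min(1,a\ell^{-j}).$$

Given $t_1,\dots,t_{j-1}$, the image of $dt_j$ under $t_j\mapsto r_j$ has density at most $2n$. Hence the tuples with $t_1\in S$ and $\ell\le\lambda\le1$ have measure at most $C|S|\lambda^{n-1}\log^n(2/\lambda)$.

The tuples with $\ell\le a$ thus contribute at most $C|S|a^n\log^n(1/a)$, and $n\ge e(n)$. Split the remaining tuples into $O(\log(1/a))$ classes $\lambda/2<\ell\le\lambda$, where $\lambda=a^x$ and $0\le x\le1$. One class contributes at most $C|S|a^{\psi(x)}\log^n(1/a)$, where
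$$\psi(x)=(n-1)x+\sum_{j=0}^{n-1}(1-jx)_+.$$
This piecewise affine function attains its minimum on $[0,1]$ at $0$ or at some $1/k$ with $1\le k\le n-1$. Since $\psi(0)=n$ and $\psi(1/k)=(n+b_k)/k$, we have $\psi\ge e(n)$. This proves (1). ∎

## 3. Three geometric lemmas

Let $M(F,\delta)$ be the number of $\delta$-cubes that meet $\{|F|\le\delta^s\}$.

Fix $C_0$ and suppose that $\|F\|\le C_0$. On a $\delta$-cube, $F$ differs from its Taylor polynomial of degree $r$ at the centre by at most $A_0\delta^s$, where $A_0=A_0(C_0,d,s)$. Put $A=2A_0+1$.

Call a $\delta$-cube $q$ **$\eta$-long** if $\{x\in q:|F(x)|\le A\delta^s\}$ has a connected component of diameter at least $\eta\delta$. Let $K_\eta(F,\delta)$ be the number of such cubes.

**Lemma 2.** For each $\varepsilon>0$ there are $\eta$ and $C$ such that, whenever $\|F\|\le C_0$,
$$M(F,\delta)\le C\delta^{-\varepsilon}\Big(1+\sum_{\delta\le\delta'\le1}K_\eta(F,\delta')\Big).$$

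*Proof.* Let $T$ be the Taylor polynomial on a $\delta$-cube $q$, and put $Z=\{x\in q:|T|\le(A_0+1)\delta^s\}$. Then
$$q\cap\{|F|\le\delta^s\}\subset Z\subset\{|F|\le A\delta^s\}.$$
The set $Z$ has boundedly many components. If $q$ is not $\eta$-long, each component meets at most $2^d$ of the $\eta\delta$-cubes. Consequently
$$M(F,\eta\delta)\le C_1M(F,\delta)+\eta^{-d}K_\eta(F,\delta),$$
with $C_1\ge1$ independent of $\eta$. Choose $\eta<1$ with $C_1\le\eta^{-\varepsilon}$ and iterate from $M(F,1)\le1$. This proves the lemma when $\delta$ is a power of $\eta$. For $\eta^{j+1}<\delta\le\eta^j$, use $M(F,\delta)\le\eta^{-d}M(F,\eta^j)$. ∎

The next lemma turns closeness to an algebraic hypersurface into a one-dimensional condition.

**Lemma 3.** Let $R$ be a nonzero real polynomial on $\mathbb R^d$ of degree at most $D'$, and put $V=\{0,\dots,D'\}^{d-1}\times\{1\}$. Suppose $z$ is within distance $b$ of a zero of $R$. Then for some $v\in V$, the polynomial $u\mapsto R(z+uv)$ is nonzero and has a complex root of modulus at most $C(d,D')\,b$.

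*Proof.* Write $R(z+w)=\sum_kR_k(w)$ with $R_k$ homogeneous of degree $k$. A homogeneous polynomial of degree at most $D'$ that vanishes on $V$ is zero. By equivalence of norms,
$$|R_k(w)|\le C|w|^k\max_{v\in V}|R_k(v)|.$$
If $R(z)=0$, choose $v$ for which some $R_k(v)\ne0$, and take the root $u=0$.

Otherwise normalize so that $R(z)=1$. Let $m\in(0,\infty]$ be the least modulus of a root of any of the polynomials $R(z+uv)$, $v\in V$. Factoring each as $\prod(1-u/u_i)$ gives $|R_k(v)|\le2^{D'}m^{-k}$. Evaluating at a zero $z+w$ with $|w|\le b$ gives $1\le C\sum_{k=1}^{D'}(b/m)^k$. Hence $m\le Cb$. ∎

For gradients we use the following lemma instead. Write $x=(y,t)\in\mathbb R^{d-1}\times\mathbb R$.

**Lemma 4.** Let $\varphi$ be a real polynomial of degree at most $r+1$, let $q$ be a $\delta$-cube, and let $b>0$. The planar set
$$\Sigma=\{(t,\partial_t\varphi(y,t)):(y,t)\in q,\ |\nabla_y\varphi(y,t)|\le b\}$$
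has area at most $C(d,r)\,b\delta$.

*Proof.* For $d=1$ the set is a curve. For $d\ge2$, choose for each $(t,\tau)\in\Sigma$ a corresponding point $y=Y(t,\tau)$, semialgebraically in all the data. Put $H_j=\partial_{y_j}\varphi(Y,t)$. On an open set $O\subset\Sigma$ of full area, $Y$ is $C^2$ and
$$d\big(\varphi(Y,t)\big)=\tau\,dt+\sum_jH_j\,dY_j.$$
Taking the exterior derivative gives $d\tau\wedge dt=-\sum_jdH_j\wedge dY_j$. Therefore
$$|\Sigma|\le\sum_j\int_O|\operatorname{Jac}(H_j,Y_j)|.$$
The map $(H_j,Y_j)$ takes values in a rectangle of area $2b\delta$. Each value has boundedly many regular preimages, because these are isolated points of a fibre in a fixed semialgebraic family. The area formula finishes the proof. ∎

## 4. Polynomial perturbations of a fixed map

Consider $F=G+P$, where $P(x)=\sum_{j=1}^dP_j(x_j)$, in one of two settings.

* **Vector setting.** The map $G$ is arbitrary. The components of all the $P_j:\mathbb R\to\mathbb R^d$ are independent and uniform in $\mathcal P_D$.
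* **Gradient setting.** The map $G$ is a gradient, and $P_j=\pi_je_j$ with the $\pi_j$ independent and uniform in $\mathcal P_D$. Then $P$ is also a gradient.

**Proposition 5.** Let $(D,p,s)$ be admissible and let $\varepsilon>0$. In either setting, uniformly over $\|G\|\le1$,
$$\langle M(G+P,\delta)^p\rangle\le C\delta^{-\varepsilon}.$$

Let $m$ be the number of random coefficients of $P$. For $L\ge1$, the law of $P/L$ has density at most $L^m$ with respect to that of $P$. So the proposition implies
$$\big\langle M\big((G+P)/L,\delta\big)^p\big\rangle\le CL^m\delta^{-\varepsilon}\qquad\text{whenever }L\ge\max(1,\|G\|).\tag{3}$$

*Proof.* We use induction on $d$, with the convention $M=1$ in dimension zero. Choose $C_0$ to bound the norm of $G$ plus any partial sum of the $P_j$. By Lemma 2 and Minkowski's inequality, it suffices to prove that
$$\langle K_\eta(F,\delta)^p\rangle\le C(\eta,\varepsilon)\,\delta^{-\varepsilon}\tag{4}$$
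for all fixed $\eta$ and $\varepsilon$. Constants below may depend on $\eta$. Put $a=A\delta^s$.

In a long cube, some component of $\{|F|\le a\}$ projects onto an interval of length at least $\eta\delta$ on some coordinate axis. By symmetry it suffices to bound the number $K$ of cubes for which this holds for the last axis. For such a cube $q=q'\times I$,
$$\big|\{t\in I:\ |F(y,t)|\le a\text{ for some }y\in q'\}\big|\ge\eta\delta.\tag{5}$$

Fix $P_1,\dots,P_{d-1}$. On each $\delta$-cube $q$, let $T$ be the Taylor polynomial of $G+\sum_{j<d}P_j$. It does not depend on $P_d$. At the points appearing in (5),
$$|T(y,t)+P_d(t)|\le2a.\tag{6}$$

In the vector setting, let $V$ be the set in Lemma 3, with $D'$ as chosen in Step 1. In the gradient setting, let $V=\{e_d\}$. For each $v\in V$ write
$$P_d=P^\perp+\pi v,$$
where $\pi$ is the last component of $P_d$, and $P^\perp$ has last component zero. In the gradient setting $P^\perp=0$.

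**Step 1: reduction to scalar conditions.** We construct sets $\Gamma_{q,v}(t)\subset\mathbb R$ of bounded cardinality. They are semialgebraic in $(t,P^\perp)$ and do not depend on $\pi$. They have the following property.

> $(*)$ If $q$ satisfies (5), then for a subset of the times in (5) of measure at least $\eta\delta/2$, there is $v\in V$ with $\operatorname{dist}(\pi(t),\Gamma_{q,v}(t))\le Ca$.

*Vector setting.* The $d+1$ polynomials $t,T_1,\dots,T_d$ in $d$ variables satisfy a nonzero polynomial relation
$$R(t,T(y,t))\equiv0$$
of degree at most $D'=D'(d,r)$. Indeed, the number of unknown coefficients grows like $D'^{\,d+1}$, while the number of linear conditions is $O(D'^{\,d})$.

Let $\Gamma_{q,v}(t)$ consist of the real parts of the roots of
$$u\mapsto R\big(t,-P^\perp(t)-uv\big),$$
and let it be empty if this polynomial vanishes identically. For all but finitely many $t$, the polynomial $R(t,\cdot)$ is nonzero. By (6), the point $z=-P_d(t)$ is within $2a$ of one of its zeros. Lemma 3 now gives $(*)$.

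*Gradient setting.* Here $T=\nabla\varphi$ with $\deg\varphi\le r+1$. Let $\Sigma$ be the set in Lemma 4 with $b=2a$, and let $\Sigma_t$ be its fibre over $t$. Each fibre is a union of boundedly many points and compact intervals. Put $\Gamma_{q,e_d}(t)=-\partial\Sigma_t$.

By Lemma 4 and Markov's inequality, $|\Sigma_t|\le Ca$ outside a set of times of measure at most $\eta\delta/2$. For the remaining times, every point of $\Sigma_t$ is within $Ca$ of $\partial\Sigma_t$. By (6), $-\pi(t)$ is within $2a$ of $\Sigma_t$. This gives $(*)$.

**Step 2: the count on a slice.** Define $\Pi_v:\mathbb R^d\to\mathbb R^{d-1}$ by $\Pi_vz=(z_j-v_jz_d)_{j<d}$. Since $\Pi_vv=0$, the map
$$\Pi_vF(y,t)=\big[\Pi_vG(y,t)+\Pi_vP^\perp(t)\big]+\sum_{j<d}\Pi_vP_j(y_j)\tag{7}$$
does not depend on $\pi$. For a large constant $L$, let
$$n_v(t)=M\big(\Pi_vF(\cdot,t)/L,\delta\big),$$
computed in dimension $d-1$. If $t$ belongs to the set in (5), then $q'$ is counted by $n_v(t)$.

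The bracket in (7) has bounded $C^s$ norm in $y$, uniformly for $P^\perp$ in a fixed bounded set. The random coefficients of the $\Pi_vP_j$ have bounded joint density and bounded support. In the gradient setting, (7) is again of gradient type in $y$. Hence, for $L$ large, the induction hypothesis gives
$$\langle n_v(t)^p\rangle_{P_1,\dots,P_{d-1}}\le C\delta^{-\varepsilon/2},\tag{8}$$
uniformly in $t$ and $P^\perp$.

**Step 3: summation.** Fix $v$ and $P^\perp$, and ignore the finitely many endpoints of the dyadic intervals of length $\delta$. For $t\in I$, list with repetition the points of the sets $\Gamma_{q'\times I,v}(t)$, over all $q'$ counted by $n_v(t)$. This gives measurable functions $g_1(t),\dots,g_{\nu(t)}(t)$ that do not depend on $\pi$, with
$$\nu(t)\le Cn_v(t)\le C\delta^{1-d}.$$
Put $S_l=\{t:\nu(t)\ge l\}$ and
$$W_v=\sum_l\big|\{t\in S_l:|\pi(t)-g_l(t)|\le Ca\}\big|.$$
Property $(*)$ gives $K\eta\delta/2\le\sum_vW_v$.

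Since $|S_l|^{1/p}\le\|\nu\|_{L^p[0,1]}/l$, Lemma 1 and Minkowski's inequality give
$$\langle W_v^p\rangle_\pi^{1/p}\le Ca^{1/s}\sum_l|S_l|^{1/p}\le C\delta\log(2/\delta)\,\|n_v\|_{L^p[0,1]}.$$
The change of variables $P_d\mapsto(P^\perp,\pi)$ has determinant $\pm1$, and its image lies in the product of a fixed bounded set with $\mathcal P_D$. Therefore
$$\langle K^p\rangle_{P_d}\le C\log^p(2/\delta)\sum_{v\in V}\iint n_v(t)^p\,dt\,dP^\perp,$$
where the $P^\perp$ integral is absent if there are no such coefficients. Averaging over $P_1,\dots,P_{d-1}$ and using (8) proves (4). ∎

## 5. Proofs of the upper bounds

By a finite covering and rescaling, we may assume that $F$ is defined near $Q$. It suffices to bound $N=N(F,Q_0)$, where $Q_0=[\frac14,\frac34]^d$.

In all three theorems $\|F\|$ has all moments; in the Gaussian case this is Fernique's theorem. Also, $F(x)$ has a uniformly bounded density on $Q$, since richness implies that $F(x)$ is non-degenerate. By Fubini's theorem,
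$$\mathbb E\,|\{x\in Q:|F(x)|\le a\}|\le Ca^d.\tag{9}$$

We use the following tube estimate. *If a compact connected subset of a cube has diameter at least $\ell$, and $w$ is at most the side of the cube, then its $w$-neighbourhood in the cube has volume at least $\ell w^{d-1}$.* To see this, slice perpendicularly to a coordinate that realizes the diameter.

### Removing the discretization

Let $N_\delta$ be the number of $\delta$-cubes that contain a zero of $F$. The next lemma is a quantitative form of the local-time argument in [AAL].

**Lemma 6.** There is $\kappa>0$ such that $\mathbb P(N>N_\delta)\le C\delta^\kappa$.

*Proof.* Assume $\delta\le1/4$ and put $\sigma=\min(s,2)$. If $N>N_\delta$, there are distinct zeros $x,x'\in Q_0$ with $|x-x'|\le\delta$. Consider the segment of length $\delta$ that starts at $x$ and passes through $x'$. It lies in $Q$.

By Rolle's theorem, the derivative of each component of $F$ along the segment vanishes somewhere. If $\|F\|\le L$, it follows that $|F|\le CL\delta^\sigma$ on the segment, and hence on its $\delta^\sigma$-neighbourhood. That neighbourhood has volume at least $\delta^{1+\sigma(d-1)}$. By (9) and Markov's inequality,
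$$\mathbb P(N>N_\delta)\le CL^d\delta^{\sigma-1}+\mathbb P(\|F\|>L).$$
Take $L=\delta^{-(\sigma-1)/(2d)}$. ∎

To prove $\mathbb EN^p<\infty$, it is now enough to find $p'>p$ such that, for every $\varepsilon>0$,
$$\mathbb P(N_\delta\ge n)\le C_\varepsilon\,\delta^{-\varepsilon}n^{-p'}\quad\text{for all }\delta\text{ and }n\ge1.\tag{10}$$
Indeed, choosing $\delta$ comparable to $n^{-p'/\kappa}$ then gives $\mathbb P(N\ge n)\le Cn^{-p'+\varepsilon p'/\kappa}$.

### Proof of Theorem 3

Put $p'=1+(s-1)/d$ and $L=\delta^{-\varepsilon}$. Let $\mathcal E$ be the event $\|F\|\le L$. On $\mathcal E$, apply Lemma 2 to $F/L$ with $C_0=1$, and write $K=K_\eta(F/L,\delta')$.

By the tube estimate, each long $\delta'$-cube contains a set of volume at least $\eta\,\delta'^{\,1+s(d-1)}$ on which $|F|\le(A+1)L\delta'^{\,s}$. So (9) gives
$$\mathbb E[K1_{\mathcal E}]\le CL^d\delta'^{\,s-1}.$$
Since $K\le\delta'^{\,-d}$, it follows that $\mathbb E[K^{p'}1_{\mathcal E}]\le CL^d$.

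Now $N_\delta\le M(F/L,\delta)$, so Lemma 2 yields
$$\mathbb E[N_\delta^{p'}1_{\mathcal E}]\le C\delta^{-\varepsilon(p'+d)}\log^{p'}(2/\delta).$$
Off $\mathcal E$ we use $N_\delta\le\delta^{-d}$ and $\mathbb P(\mathcal E^c)\le C\delta^{dp'}$. Since $\varepsilon$ is arbitrary, (10) follows. ∎

### A shift inequality

Let $F$ be Gaussian, let $0<\theta<1$, and let $h$ range over a bounded subset of its Cameron–Martin space $\mathcal H$. The Cameron–Martin formula and Hölder's inequality give, for every measurable set $\mathcal A$ of paths,
$$\mathbb P(F\in\mathcal A)\le C\,\mathbb P(F+h\in\mathcal A)^\theta,\qquad \mathbb P(F+h\in\mathcal A)\le C\,\mathbb P(F\in\mathcal A)^\theta.\tag{11}$$

### Proof of the upper bound in Theorem 2

Let $x_0$ be the centre of $Q$, and put $H(x)=\operatorname{Cov}(F(x),F(x_0))$. This matrix function is $C^s$, and its columns belong to $\mathcal H$. By using sufficiently small cubes in the covering, we may assume that $H$ is invertible on $Q$.

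Use the vector setting with the admissible triple $(0,s,s)$, so that $P$ is a constant vector. The field $F+HP$ has the same zeros as $H^{-1}F+P$. Apply (3) with $G=H^{-1}F$ and $L=1+\|G\|$, which has all moments. We obtain
$$\big\langle\mathbb P\big(N_\delta(F+HP)\ge n\big)\big\rangle\le C\delta^{-\varepsilon}n^{-s}.$$
By (11), estimate (10) holds with $p'=\theta s$ for every $\theta<1$. ∎

### Proof of Theorem 1(a)

Choose $p<p'<p_1$ with $s>s_*(p_1)$. Put $D=\lceil p_1\rceil$ and $\theta=p'/p_1$. Use the vector or gradient setting according to the type of $F$. Fix $0<\varepsilon<1$ and an integer $J\ge s/\varepsilon$.

For each $x\in Q$ and each perturbation $P$, there is a smooth $h_{x,P}\in\mathcal H$, linear in $P$, with the same $J$-jet as $P$ at $x$. Its norms in $\mathcal H$ and in $C^{J+1}(Q)$ can be bounded uniformly. Indeed, by richness and compactness, one finite-dimensional space of smooth elements of $\mathcal H$ maps onto the jets at every point of $Q$, and the right inverse of least norm is continuous in $x$. In the gradient case, apply this argument to $f$ and the $(J+1)$-jet of a polynomial primitive of $P$.

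Choose a dyadic $\rho$ with $\delta^\varepsilon/2<\rho\le\delta^\varepsilon$. On a $\rho$-cube $\Delta$ with centre $x$,
$$|h_{x,P}-P|\le C\rho^J\le C_2\delta^s,$$
where we take $C_2\ge1$.

Let $\mathcal A_\Delta$ be the set of paths having a zero in at least $\rho^dn$ of the $\delta$-cubes contained in $\Delta$. If $F+h_{x,P}\in\mathcal A_\Delta$, then
$$M\big((F+P)/L,\delta\big)\ge\rho^dn,\qquad\text{where }L=C_2+\|F\|.$$
By (3), Markov's inequality and Fubini's theorem,
$$\big\langle\mathbb P(F+h_{x,P}\in\mathcal A_\Delta)\big\rangle\le C\delta^{-\varepsilon}(\rho^dn)^{-p_1}.$$
If $N_\delta\ge n$, then $F\in\mathcal A_\Delta$ for one of the $\rho^{-d}$ cubes $\Delta$. So (11) gives
$$\mathbb P(N_\delta\ge n)\le C\delta^{-\varepsilon(1+d+dp')}n^{-p'}.$$
Since $\varepsilon$ is arbitrary, this proves (10). ∎

## 6. Sharpness

### Proof of Theorem 1(b)

Choose $s<s_1<s_2<s_*(p)$, and choose $k$ with $s_*(p)=kp/(p+b_k)$. Then $k\ge2$, $s_2<k$, and
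$$b_k+p-\frac{pk}{s_2}<0.\tag{12}$$

Let $X,X_1,\dots,X_d$ be independent centred stationary real Gaussian fields with spectral density $\exp(-|\lambda|^{1/4})$. They are smooth. Their Cameron–Martin space, restricted to $Q$, contains every polynomial. To see this, multiply the polynomial by a compactly supported Gevrey cutoff of order $2$ that equals $1$ on $Q$. The product $h$ satisfies $|\hat h(\lambda)|\le Ce^{-c|\lambda|^{1/2}}$, so $\int|\hat h|^2e^{|\lambda|^{1/4}}d\lambda<\infty$.

For a finite symmetric measure $\mu$, let $Y_\mu$ be an independent centred stationary Gaussian field with spectral measure $\mu$. In the vector and gradient cases respectively, put
$$F_\mu=(X_1+Y_\mu,X_2,\dots,X_d),\qquad \|\mu\|_*=\int(1+|\lambda|)^{2s_1}\,d|\mu|,$$
$$F_\mu=\nabla(X+Y_\mu),\qquad \|\mu\|_*=\int(1+|\lambda|)^{2s_1+2}\,d|\mu|.$$
By Kolmogorov's criterion, $F_\mu$ has $C^s$ paths if $\|\mu\|_*<\infty$. The same criterion gives tightness. Hence, if $\mu_j\to\mu$ weakly with $\|\mu_j\|_*$ bounded, then $F_{\mu_j}\to F_\mu$ in law in $C^1(Q)$.

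Let $\Phi(\mu)$ be the $p$-th moment of the number of non-degenerate zeros of $F_\mu$ in the interior of $Q$. This count is lower semicontinuous on $C^1(Q)$. So along such sequences,
$$\Phi(\mu)\le\liminf_j\Phi(\mu_j).\tag{13}$$

**Claim.** If $\mu$ has compact support, there are symmetric measures $\nu_\ell$, each with two atoms, such that $\|\nu_\ell\|_*\to0$ and $\Phi(\mu+\nu_\ell)\to\infty$ as $\ell\to0$.

Assume the claim for now. The absolutely continuous symmetric nonnegative measures with $\|\mu\|_*<\infty$ form a complete metric space. In it, each set $\{\Phi>n\}$ is open by (13). It is also dense: truncate a given measure, add $\nu_\ell$, and smooth the two atoms slightly, using (13) again.

By Baire's theorem, some $\mu$ in this space has $\Phi(\mu)=\infty$. By stationarity and Minkowski's inequality, the $p$-th moment is then infinite in every cube. This proves (b).

*Proof of the claim.* The field $F=F_\mu$ is smooth. Its Cameron–Martin space on $Q$ contains all polynomial gradient fields. Hence, with positive probability, $F$ is as close as we wish in $C^k(Q)$ to
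$$\big((x_1-\tfrac12)^k,\ x_2-\tfrac12,\ \dots,\ x_d-\tfrac12\big).$$
Fix such an event. On it, the equations $F_2=\dots=F_d=0$ define a graph $(t,\gamma(t))\in Q_0$ over $[\frac14,\frac34]$, with $\gamma$ being $1$-Lipschitz. (For $d=1$ there is no $\gamma$.) Moreover, $g(t)=F_1(t,\gamma(t))$ is $C^k$-close to $(t-\frac12)^k$.

It follows that $g^{(k-1)}$ vanishes at some $t_0$ near $\frac12$. The Taylor polynomial $\tau$ of $g$ at $t_0$ of degree $k-2$ has coefficients in $[-\frac12,\frac12]$, and
$$|g(t)-\tau(t)|\le2|t-t_0|^k.$$

Let $\mathcal A_\ell$ be the set of maps for which some $1$-Lipschitz graph in $Q_0$, over an $x_1$-interval of length $2\ell$, satisfies
$$F_2=\dots=F_d=0,\qquad |F_1|\le(k+1)\ell^k.$$
This set is closed under uniform convergence. On our event, $F+\pi(x_1)e_1\in\mathcal A_\ell$ whenever
$$\pi=-\tau+\sum_{j=0}^{k-2}\beta_j(t-t_0)^j,\qquad|\beta_j|\le\ell^{k-j}.$$
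For small $\ell$, these polynomials form a subset of $\mathcal P_{k-2}$ of probability $\ell^{2+\dots+k}=\ell^{b_k}$. Fubini's theorem and (11) therefore give, for each $\theta<1$,
$$\mathbb P(F\in\mathcal A_\ell)\ge c_\theta\,\ell^{b_k/\theta}.$$

Put $\omega=\ell^{-k/s_2}$, so that $\omega\ell\to\infty$. Add to $F$ the field
$$\ell^k(\xi\cos\omega x_1+\xi'\sin\omega x_1)\,e_1,$$
where $\xi,\xi'$ are independent standard normal variables, independent of $F$. This adds to $\mu$ a measure $\nu_\ell$ with atoms at $\pm\omega e_1$. Its mass is $\ell^{2k}$ in the vector case and $\ell^{2k}\omega^{-2}$ in the gradient case. In both cases, $\|\nu_\ell\|_*\le C\omega^{2(s_1-s_2)}\to0$.

Suppose that $F\in\mathcal A_\ell$ and $\xi^2+\xi'^2>(k+1)^2$. Along the graph, the first component of the new field changes sign at least $c\omega\ell$ times, while the other components vanish. Almost surely all these zeros are non-degenerate. This is Bulinskaya's lemma, which holds for every $C^1$ field $\mathbb R^d\to\mathbb R^d$ with uniformly bounded one-point density [AAL]. Thus
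$$\Phi(\mu+\nu_\ell)\ge c\,\ell^{\,b_k/\theta+p-pk/s_2}.$$
By (12), this tends to infinity when $\theta$ is close to $1$. ∎

### Proof of the Corollary

If $\beta>2s_*(p)$, the paths are $C^s$ for some $s>s_*(p)$. If $\mu$ has infinite support, the process is rich, and Theorem 1(a) applies to the process minus the level.

If $\mu$ has finite support, the process minus the level is almost surely a nonzero solution of a fixed linear differential equation with constant coefficients. Its number of zeros in a bounded interval is then bounded by a constant.

For $\beta<2s_*(p)$, use the construction above with $d=1$ and $2s_1>\beta$. ∎

### Sharpness in Theorem 2

Let $s<s'<p$ and $\omega_n=2^{n^2}$. Take a smooth function $\chi$ supported in $(1,2)$ and equal to $1$ on $[\frac54,\frac74]$. Put
$$g(t)=\sum_{n\ge1}\omega_n^{-s'}\chi(2^nt)\sin(\omega_nt).$$
The terms have disjoint supports and $C^s$ norms $O(\omega_n^{s-s'})$, so $g\in C^s$.

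Let $F(x)=(g(x_1),x_2,\dots,x_d)+\xi$, with $\xi$ standard Gaussian in $\mathbb R^d$. For large $n$, with probability at least $c\omega_n^{-s'}$, this field has at least $c2^{-n}\omega_n$ zeros in $Q$. Hence
$$\mathbb EN(F,Q)^p\ge c\,2^{-np}\omega_n^{p-s'}\to\infty.\qquad∎$$
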